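# CLOSED FLATS AND HIGHER RANK SUBMANIFOLDS OF NONPOSITIVELY CURVED REAL ANALYTIC MANIFOLDS

Claude

*Autonomous unpublished manuscript*

ABSTRACT. We study the flats of a closed nonpositively curved real analytic manifold of arbitrary dimension. We show that finitely many closed higher rank submanifolds contain all closed maximal flats. We deduce that the fundamental group is hyperbolic relative to virtually abelian subgroups unless it contains $\mathbb Z\times\mathbb F_2$ or an irreducible higher rank lattice.

## 1. INTRODUCTION

Let $M=\Gamma\backslash X$ be a closed real analytic manifold of nonpositive sectional curvature, with universal cover $X$. A complete totally geodesic submanifold of $X$ of dimension at least two has *higher rank* if each of its geodesics has a distinct parallel in it. It is *closed* if its stabilizer in $\Gamma$ acts cocompactly on it. By rank rigidity (see [Bal95]), a closed higher rank submanifold is a product or a symmetric space. Flats will have dimension at least two, and a flat is *maximal* if it lies in no larger flat.

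In dimension four, Schroeder [Sch89] proved that the maximal higher rank submanifolds are closed and finite in number modulo $\Gamma$. The large scale geometry of these 4-manifolds has been developed from his theorem. Hummel and Schroeder [HS98] described the Tits boundary, and Xie [Xie04] proved the Tits alternative. Hindawi [Hin04] showed that having nonstandard Tits components is a quasi-isometry invariant, and that in their absence an irreducible $M$ has relatively hyperbolic fundamental group.

Abresch and Schroeder [AS96] constructed examples in higher dimensions with many intersecting higher rank submanifolds. The basic general theorem is that of Bangert and Schroeder [BS91]: if $X$ contains a $k$-flat, then it contains a closed one. To our knowledge, no finiteness theorem was available in arbitrary dimension. Nor was it known whether a nonflat product in $X$ forces a closed nonflat higher rank submanifold. We prove both.

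Let $S\subset SM$ be the compact set of unit vectors tangent to flats.

**Theorem 1.1.** *Let $M=\Gamma\backslash X$ be a closed nonpositively curved real analytic manifold. There are finitely many closed higher rank submanifolds $W_1,\dots,W_N$ of $X$ with the following properties.*

1. *Every closed maximal flat, of any dimension, lies in a $\Gamma$-translate of some $W_i$.*
2. *The same holds for almost every flat, with respect to any translation invariant probability measure on the framed maximal $k$-flats of $M$.*
3. *If $S\ne\emptyset$, the topological entropy of the geodesic flow on $S$ is the largest of the entropies of the compact quotients of the $W_i$.*

In particular, rank rigidity has the following local form.

**Corollary 1.2.** *If $X$ has infinitely many closed maximal flats modulo $\Gamma$, then all but finitely many lie in closed nonflat submanifolds which are products or higher rank symmetric spaces.*

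Analyticity is needed, as nongeometric graph manifolds with smooth nonpositively curved metrics show.

By [BS91], $\Gamma$ is hyperbolic exactly when it contains no $\mathbb Z^2$. Theorem 1.1 leads to the corresponding criterion for isolated flats. Hruska and Kleiner [HK05, Theorem 1.2.1] proved that $X$ has isolated flats if and only if $\Gamma$ is hyperbolic relative to virtually abelian subgroups.

**Theorem 1.3.** *For $M$ as above, the following are equivalent.*

1. *$X$ has isolated flats.*
2. *$\Gamma$ contains neither $\mathbb Z\times\mathbb F_2$ nor an irreducible cocompact lattice of a symmetric space of noncompact type and rank at least two.*
3. *Every closed higher rank submanifold of $X$ is flat.*
4. *$S$ is empty or has zero topological entropy.*

Condition (1) is a quasi-isometry invariant [HK05, Dru09], so we obtain the following.

**Corollary 1.4.** *Let $X_1$ and $X_2$ be quasi-isometric universal covers of closed nonpositively curved real analytic manifolds. If one contains a closed nonflat higher rank submanifold, so does the other.*

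We do not prove that the $W_i$ contain every flat, which would be the full analogue of Schroeder's theorem. We obtain that only under the conditions of Theorem 1.3.

The idea of treating flats as a dynamical system on an analytic set comes from [BS91]. Filip, Fisher and Lowe [FFL24] used analytic sets to study infinite families of closed totally geodesic hypersurfaces. Our walls are the Lyapunov hyperplanes of Katok and Spatzier [KS96], and the monotone quadratic forms are in the style of Wojtkowski [Woj85]. The treatment of lattices in products follows Eberlein [Ebe96] and Caprace and Monod [CM09].

Section 2 contains background and two convexity lemmas. In Section 3 we place a sequence of flats in an analytic family whose tangent spaces split along finitely many walls. Sections 4 and 5 treat reducible and irreducible systems of walls. The theorems are proved in Section 6.

## 2. BACKGROUND

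We refer to [BGS85, Bal95, BH99] for nonpositive curvature. A *subspace* is a nonempty complete connected totally geodesic submanifold of $X$. The *hull* of a set is the smallest subspace containing it. A closed convex set has interior points in its hull. We use the following standard facts.

* The subspaces parallel to a subspace $A$ fill a subspace $P(A)=A\times A^\perp$. Having no parallel other than itself is an open condition on $A$. A flat $F$ is maximal exactly when $P(F)=F$.
* If an analytic convex function on a subspace attains its minimum, its minimum set is a subspace.
* The centralizer in $\Gamma$ of a finite set acts cocompactly on the set of points which that finite set moves by at most a given constant.
* An $m$-dimensional subspace is closed if its image in $M$ has finite $m$-dimensional measure. Indeed, its translates then form a locally finite family.

**Lemma 2.1.** *Let $A\subset Y$ be subspaces, and suppose that $A$ has no other parallel in $Y$. If a convex function on $Y$ is bounded above on $A$, then it attains its minimum at every point of $A$.*

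*Proof.* The function is constant on $A$. Suppose that a nonempty sublevel set $C$ has smaller level. The function is nonincreasing on every ray asymptotic to a ray of $A$, so $\partial_\infty A\subset\partial_\infty C$. Hence $d(\cdot,C)$ is bounded on each geodesic of $A$, and is constant on $A$. The projection of $A$ to $C$ is then another parallel of $A$. $\square$

In particular, a maximal flat within bounded distance of a subspace lies in that subspace.

A *Jacobi field along a subspace* $Y$ is a section $J$ of $TX|_Y$ which is Jacobi on every geodesic of $Y$. The normal part of a variation of $Y$ through subspaces is an example. The function $|J|$ is convex. Thus if $J$ is bounded on a geodesic, it is parallel along that geodesic and along all its parallels in $Y$. The field is determined by its 1-jet at a point. We put $|J|_1=|J|+|\nabla J|$.

**Lemma 2.2.** *Let $Y$ be a subspace containing a product subspace $\mathbb R\times Q$. Let $E$ be a vector space of Jacobi fields along $Y$, and let $\theta\neq0$. Suppose that for each $q\in Q$ there are a norm $\|\cdot\|_q$ on $E$ and a constant $C_q$ such that*
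$$C_q^{-1}e^{\theta t}\|J\|_q\le |J|_1(t,q)\le C_qe^{\theta t}\|J\|_q\qquad(t\in\mathbb R).$$
*Fix a nonprincipal ultrafilter $\omega$ on $\mathbb N$, and put*
$$\beta_q(J)=\omega\text{-}\lim\frac1T\int_0^Te^{-2\theta t}|J(t,q)|^2\,dt,\qquad \psi(q)=\log\det\beta_q .$$

1. *The quadratic form $\beta_q$ is comparable to $\|\cdot\|_q^2$, with constants depending only on $C_q$, $\theta$ and $M$.*
2. *The function $\psi$ is convex.*
3. *Suppose that $Q$ is irreducible, $\dim Q\ge2$, and $\psi$ is affine on a convex set $C$ with interior. Then $\beta$ is constant on $C$, or $Q$ is symmetric.*

*Proof.* (1) The upper bound is clear. Suppose that $\int_t^{t+1}|J(\tau,q)|^2d\tau$ has no lower bound of the form $ce^{2\theta t}\|J\|^2_q$. Normalizing and translating by $\Gamma$, we obtain a limit Jacobi field $J$ along a subspace. It vanishes on a geodesic $c$, along which $|J|_1$ is comparable to $e^{\theta t}$.

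Put $L=\nabla J$ along $c$. Varying $c$ inside the subspace shows that $Lw$ is Jacobi for every Jacobi field $w$ along $c$ tangent to the subspace. Choose $w(t)=0$ with $w'(t)$ arbitrary. The Jacobi equation for $Lw$ gives $L'(t)w'(t)=0$. Thus $L$ is parallel, contradicting $\theta\ne0$.

(2) The function $e^{2\theta t}\beta_q(J)$ is a mean of the convex functions $e^{-2\theta\tau}|J(t+\tau,q)|^2$. Hence $\{2\theta t+\log\beta_q(J)\le0\}$ is a convex set, so $\log\beta_q(J)$ is convex in $q$. Given a geodesic $q_s$, $0\le s\le1$, choose a basis $(J_i)$ orthogonal for both $\beta_{q_0}$ and $\beta_{q_1}$. Hadamard's inequality gives
$$\det\beta_{q_s}\le\prod_i\beta_{q_s}(J_i)\le(\det\beta_{q_0})^{1-s}(\det\beta_{q_1})^s .$$

(3) On $C$ equality holds, so $\beta_{q_s}$ is diagonal with entries exponential in $s$. Thus $\beta$ maps geodesics affinely to geodesics of the symmetric space of inner products on $E$. It is locally Lipschitz, hence differentiable at some interior point, and so equals $\exp\circ\, d\beta\circ\exp^{-1}$. It is therefore a smooth totally geodesic map. The pulled back metric is parallel, and hence is a multiple of the metric of $Q$. If the multiple is nonzero, $Q$ is locally symmetric on an open set, and therefore everywhere. $\square$

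Let $\mathcal V_m$ be the compact manifold of orthonormal $m$-frames of $M$, with base point map $\pi$. Tildes denote preimages over $X$, and we often use the same letter for a frame and a lift. A frame $z$ defines $f_z=\exp\circ z:\mathbb R^m\to X$. We identify a tangent vector to $\mathcal V_m$ at $z$ with the corresponding variation field $J$ of $f_z$, and we use the metric
$$\|J\|^2=\int_{|x|\le1}|J(x)|^2dx .$$
For $y\in\mathbb R^m$, let $y\cdot z$ be the parallel translate of $z$ along $f_z(ty)$, $0\le t\le1$.

An *analytic set* will be a common zero set of global analytic functions on $\mathcal V_m$. These are the closed sets of a Noetherian topology, the Zariski topology [Fri67]. Let $Z$ be irreducible. Its proper analytic subsets have smaller dimension. Outside one of them, $Z$ is a manifold of dimension $\dim Z$ whose tangent spaces are spanned by global analytic vector fields [WB59]. We write $Z^\circ$ for the complement of such a subset, shrink it finitely often, and call its points *generic*.

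Linear algebra over the field of meromorphic functions on $Z$ gives the following principle. Spans of global analytic sections, and kernels of analytic semidefinite forms on $TZ$, have constant rank generically and are generically spanned by global analytic sections. An analytic identity between them which holds on a Zariski dense set holds generically. This applies, for example, to the fields parallel along a linear subspace $V$, which form the kernel of $\int_{|x|\le1}|\nabla_VJ|^2$.

We also use the finiteness properties of bounded subanalytic sets [BM88]. They have finitely many components, can be triangulated together with their closures, and have finite measure in their dimension. In particular, the stabilizer in $\Gamma$ of a component of $\tilde Z^\circ$ acts cocompactly on its closure.

## 3. FAMILIES OF FLATS

For $k\ge2$, the frames spanning flats form an analytic set $\mathcal F_k\subset\mathcal V_k$, on which $z\mapsto y\cdot z$ is an action of $\mathbb R^k$. A vector tangent to a submanifold of $\mathcal F_k$ is a Jacobi field along a flat, and its tangential part is a Euclidean Killing field.

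A *flat measure* is an ergodic invariant probability measure on some $\mathcal F_k$ for which almost every flat is maximal. By Bieberbach's theorem, every closed maximal flat gives one.

Given a flat measure $\mu$, choose a minimal analytic set $Z_\mu$ of positive measure. It is irreducible, and its distinct translates meet in null sets. So it has finitely many translates, and it is invariant because $\mathbb R^k$ has no proper subgroup of finite index. Thus $\mu(Z_\mu)=1$, and its proper analytic subsets are null.

**Proposition 3.1.** *Let $Z\subset\mathcal F_k$ be an irreducible invariant analytic set. For every flat measure on $Z$ and almost every generic $z$,*
$$T_zZ=E_0\oplus\bigoplus_{\chi\ne0}E_\chi ,$$
*where the $\chi$ are finitely many linear functionals and $E_\chi$ has Lyapunov exponent $\chi(y)$ in direction $y$. The fields in $E_0$ are tangential. The fields in $E_\chi$ are normal and parallel along $\ker\chi$.*

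*Proof.* The decomposition is Oseledets' theorem for $\mathbb R^k$-actions, applied on the union of the translates of $Z^\circ$. A field $J\in E_\chi$ decays in all directions with $\chi<0$, so its tangential part is zero. By convexity, $|J|$ is nonincreasing in all directions with $\chi\le0$. Hence $J$ is parallel along $\ker\chi$.

No field in $T_zZ$ has a nonzero parallel normal part. Indeed, the fields with parallel normal part form a distribution near $z$. Its integral curves consist of parallel flats, and the flat of $z$ is maximal.

Let $N_0$ be the bundle of normal parts of $E_0$, and let $N_i\subset N_{i-1}$ consist of the fields parallel along $e_i$. These are invariant bundles with zero exponents, and $N_k=0$. If $N_0\ne0$, choose $i$ with $N_{i-1}\ne0=N_i$, and put
$$q_t(J)=\langle J,\nabla_{e_i}J\rangle(te_i).$$
Since $\frac d{dt}q_t(J)\ge|\nabla_{e_i}J|^2$, the form $q_1-q_0$ is positive definite on $N_{i-1}$. Hence it is at least $c(z)\max(|q_0|,|q_1|)$ for a positive measurable function $c$. By the ergodic theorem, a positive value of $q_n(J)$ grows exponentially in forward time, and a negative value grows exponentially in backward time. This contradicts the vanishing of the exponents. $\square$

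A generic point is *regular* if its flat is maximal, the conclusions above hold, and it is recurrent in a dense set of directions. Almost every generic point is regular, for every flat measure on $Z$.

**Definition 3.2.** An irreducible invariant analytic set $Z\subset\mathcal F_k$ is a *split family* if its regular points are Zariski dense and there are distinct hyperplanes $H_1,\dots,H_r\subset\mathbb R^k$, the *walls*, such that generically
$$TZ=\mathcal E\oplus\mathcal J_1\oplus\dots\oplus\mathcal J_r .$$
Here $\mathcal E$ consists of the tangential fields, and $\mathcal J_i\ne0$ consists of the normal fields parallel along $H_i$. We write $\nu_i$ for a unit normal to $H_i$.

At a regular point, $\mathcal J_i$ is the sum of the $E_\chi$ with $\ker\chi=H_i$.

**Proposition 3.3.** *Let $(\mu_j)$ be a sequence of flat measures on $\mathcal F_k$. After passing to a subsequence and rotating each $\mu_j$ by an element of $SO(k)$, they lie on a split family $Z$, and each proper analytic subset of $Z$ is null for all but finitely many $\mu_j$.*

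*Proof.* Among the Zariski closures of the sets $\bigcup_{j\in I}SO(k)Z_{\mu_j}$ with $I$ infinite, choose a minimal one, $Z'$. A proper analytic subset contains only finitely many of the sets $SO(k)Z_{\mu_j}$. So $Z'$ is irreducible and its regular points are Zariski dense.

For generic $z$, choose a basis $(J_a)$ of the normal parts of $T_zZ'$. Consider the polynomial in $y$
$$\det\Big(\int_{|x|\le1}\langle\nabla_yJ_a,\nabla_yJ_b\rangle\Big).$$
At a regular point it is a nonzero multiple of $\prod_\chi\chi(y)^{2\dim E_\chi}$. Normalize it to have mean one on the unit sphere, and call the result $p_z$. The map $p$ is meromorphic and $SO(k)$-equivariant. It is constant on the orbits of regular points, so it is translation invariant by density.

At a regular point, recurrence in a direction with $\chi<0$ now shows that $dp$ vanishes on $E_\chi$. Also $dp(E_0)$ is tangent to the $SO(k)$-orbit of $p_z$. Hence every $SO(k)$-invariant polynomial in $p_z$ has zero differential on a Zariski dense set, and is constant. So the generic $p_z$ lie in one orbit. After rotating the measures and discarding finitely many, the kernels of all their exponents on $TZ'$ belong to one finite set.

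Now take a minimal Zariski closure $Z\subset Z'$ of an infinite union of the rotated sets $Z_{\mu_j}$. It is irreducible, and its proper analytic subsets are null for all but finitely many $\mu_j$ in that union. The exponents on $TZ$ occur among those on $TZ'$. Pass to a subsequence on which their kernels form the same set $\{H_1,\dots,H_r\}$. The splitting in Definition 3.2 then holds on a Zariski dense set, hence generically. $\square$

**Lemma 3.4.** *At a generic point of a split family, the rotational part of a field in $\mathcal E$ annihilates every $\nu_i$.*

*Proof.* The distribution $\mathcal E$ is the kernel of the derivative of the map sending a frame to its flat, which has constant rank. So the flat and the space of normal parts are constant along its integral curves. The normal parts determine the walls, as the zero set of the polynomial above. Thus the frames along such a curve differ by rotations fixing each $\nu_i$. $\square$

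The next two sections prove the following.

**Theorem 3.5.** *For a split family $Z$, the set $Z^\circ$ can be chosen so that the following holds. If a component of $\tilde Z^\circ$ contains a regular point, then all its flats lie in one closed higher rank subspace.*

By analytic continuation, it suffices to treat the flats of a nonempty open subset of the component. If $r=0$, nearby frames span a single flat. Its image lies in the closure of the $k$-dimensional set $\pi(Z^\circ)$, so it is closed.

From now on $r\ge1$. We call $Z$ *reducible* if there is a nontrivial orthogonal decomposition $\mathbb R^k=V_1\oplus V_2$ with every $\nu_i$ in $V_1\cup V_2$. Otherwise we say that its walls are *irreducible*.

## 4. REDUCIBLE FAMILIES

A *product lattice* on a product subspace $A\times B$, with both factors of positive dimension, is a finitely generated subgroup $\Lambda<\Gamma$ which preserves $A\times B$, acts factorwise, and is cocompact in $G_A\times G_B$. Here $G_A$ and $G_B$ are the closures of its projections to $\operatorname{Isom}(A)$ and $\operatorname{Isom}(B)$.

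We need the next proposition for nonflat products as well as flats. Let $\mathbb R^m=V_1\oplus V_2$ be a nontrivial orthogonal decomposition. Let $Z\subset\mathcal V_m$ be an irreducible analytic set invariant under the maps $z\mapsto y\cdot z$. Suppose that each $f_z(\mathbb R^m)$ is a subspace which is the product of $A_z=f_z(V_1)$ and $B_z=f_z(V_2)$. Let $\mathcal D_1\subset TZ$ consist of the fields whose restriction to $B_z$ is parallel and normal to $B_z$. Define $\mathcal D_2$ in the same way using $A_z$.

**Proposition 4.1.** *Suppose that $z$ is generic, $T_zZ=\mathcal D_1+\mathcal D_2$, and $A_z\times B_z$ has no other parallel. Then there is a product lattice $\Lambda$ on a subspace $A\times B$ such that every $A_{z'}\times B_{z'}$ with $z'$ near $z$ lies in $A\times B$, within bounded distance of a $\Lambda$-orbit.*

*Proof.* A curve is tangent to $\mathcal D_1$ exactly when the framed subspace $B_{z'}$ moves in the second factor of $P(B_{z'})$. This is an equivalence relation on frames, so $\mathcal D_1$ is integrable. The same holds for $\mathcal D_2$.

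*The local product.* Let $A(z')$ be the hull of the $A_{z''}$ with $z''$ in the local $\mathcal D_1$-leaf of $z'$. By analyticity it does not depend on the size of the leaf. It lies in the cross section of $P(B_{z'})$ through $\pi(z')$. None of the $A_{z''}$ has another parallel in $A(z')$, since $A_{z''}\times B_{z''}$ has none in $X$.

Nearby leaves of $\mathcal D_1$ and $\mathcal D_2$ intersect. Hence each $A_{z''}$ generating $A(z)$ is parallel to a subspace of $A(z')$. By Lemma 2.1, the analytic function $d(\cdot,A(z'))^2$ on $A(z)$ is minimal on all these $A_{z''}$, and so is constant. By symmetry, $A(z')$ is parallel to $A=A(z)$.

Thus, in $P(A)=A\times A^\perp$, every nearby $A_{z'}$ is tangent to the first factor and every nearby $B_{z'}$ to the second. Let $B$ be the hull of the projections of the $B_{z'}$ to $A^\perp$. Nearby frames are pairs
$$(p_1z',p_2z')\in\operatorname{Fr}(A)\times\operatorname{Fr}(B),$$
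where $\operatorname{Fr}$ denotes the manifold of frames of the appropriate size. The map $p_2$ is constant on $\mathcal D_1$-leaves. The map $p_1$ is constant on $\mathcal D_2$-leaves, because the projection of $A_{z'}$ has no other parallel in $A$. So $\mathcal D_1=\ker dp_2$, $\mathcal D_2=\ker dp_1$, and a neighborhood of $z$ in $\tilde Z$ is a product $U_1\times U_2$.

*The global product.* Let $I_1$ and $I_2$ be the ideals of analytic functions on $\operatorname{Fr}(A)$ and $\operatorname{Fr}(B)$ vanishing on $U_1$ and $U_2$. Call a connected analytic submanifold $R\subset\tilde Z\cap(\operatorname{Fr}(A)\times\operatorname{Fr}(B))$ *admissible* if $\dim R=\dim Z$ and $p_i(R)$ has ideal $I_i$ for $i=1,2$. Connected open pieces of admissible manifolds are admissible.

If $R$ and $R'$ are admissible, an analytic function vanishing on $U_1\times U_2$ vanishes on $p_1(R)\times p_2(R')$. So this product lies in $\tilde Z$. Taking $R'=U_1\times U_2$ shows that $p_1|_R$ has rank at most $\dim U_1$, and similarly $p_2|_R$ has rank at most $\dim U_2$. Hence $R$ is locally a product, and the local pieces of $p_1(R)\times p_2(R')$ are admissible. The closure $\Sigma$ of the union of all admissible manifolds is therefore a product.

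The flows $z'\mapsto ty\cdot z'$ act factorwise and are tangent to $U_1\times U_2$. So they preserve the ideals $I_i$, and hence $\Sigma$.

By analytic continuation, $\Sigma$ is the union of the closures of the admissible components of $\tilde Z^\circ$. Each such component determines $A\times B$ as the hull of its base points. It determines the factors as the hulls of the leaves of $\mathcal D_1$ and $\mathcal D_2$, and it determines the ideals $I_i$. So an element of $\Gamma$ carrying one admissible component to another preserves all these data. Since $Z^\circ$ has finitely many components, the stabilizer of the data acts cocompactly on $\Sigma$.

Let $\Lambda$ be the subgroup of this stabilizer which preserves the connected component $\Sigma_0$ of $\Sigma$ through $z$. It acts cocompactly on the connected polyhedron $\Sigma_0$, so it is finitely generated. As $\Sigma_0$ is a closed product, $G_A\times G_B$ preserves it and acts properly on it. Thus $\Lambda$ is cocompact in $G_A\times G_B$. Finally, $\pi(\Sigma_0)$ contains the nearby $A_{z'}\times B_{z'}$. $\square$

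**Proposition 4.2.** *Let $\Lambda$ be a product lattice on $A\times B$. Suppose that a maximal flat $F$ of $X$ lies in $A\times B$, within bounded distance of a $\Lambda$-orbit. Then a finite index subgroup of $\Lambda$ preserves a closed higher rank subspace.*

*Proof.* By maximality, $F=F_A\times F_B$ with both factors of positive dimension. Put $G=G_A\times G_B$. Replace $A\times B$ by the hull $Y$ of $GF$, which is again a product, and replace $G$ by its image in $\operatorname{Isom}(Y)$. We argue by downward induction on $\dim Y$, and pass freely to finite index subgroups.

By Lemma 2.1, a $\Lambda$-invariant subspace of $Y$ contains every $gF$, and so equals $Y$. We refer to this as minimality. In particular, $G$ has no nontrivial compact normal subgroup.

*Case 1: a finite index subgroup of $\Lambda$ normalizes a nontrivial abelian subgroup $C<\Gamma$.* The subspace $\operatorname{Min}(C)$ is closed, invariant, and has a Euclidean factor. It contains $F$, so it has higher rank.

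Assume from now on that Case 1 does not occur. Then no finite index subgroup of $\Lambda$ fixes a point at infinity. Otherwise its generators would have bounded displacement along a ray, and its centralizer would be infinite.

Consider the cocompact lattice $\Lambda^\circ=\Lambda\cap G^\circ$ in the identity component $G^\circ$. By Auslander's theorem, a lattice in a connected Lie group meets the largest connected normal amenable subgroup in a lattice (see [Gen15]). That intersection is virtually solvable, hence virtually abelian, and it is normal in $\Lambda$. So it is trivial, and $G^\circ$ is semisimple without compact factors. The lattice meets the center of $G^\circ$ in a subgroup of finite index, so the center is trivial as well.

The centralizer of $G^\circ$ in $G$ is a discrete product $C_A\times C_B$, and $G^\circ\times C_A\times C_B$ has finite index in $G$. The lattice $\Lambda^\circ$ has finite index in its normalizer in $G^\circ$. Hence $\Lambda$ is virtually
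$$\Lambda^\circ\times(\Lambda\cap C_A)\times(\Lambda\cap C_B).$$
Both $G_A$ and $G_B$ are noncompact, so only Cases 2 and 3 below remain.

In both cases we use the splitting theorem of Schroeder and Monod [Mon06]. It states that a product of groups acting on a proper CAT(0) space with no fixed point at infinity preserves a closed convex set which splits equivariantly. The hull of a product is a product, so by minimality $Y$ itself splits.

*Case 2: $\Lambda=\Lambda_1\times\Lambda_2$ with both factors infinite.* Write $Y=Y_1\times Y_2$ and $F=F_1\times F_2$ accordingly. By minimality, $Y_1$ is the hull of $\Lambda_1F_1$.

Let $\Lambda_2'\supset\Lambda_2$ be the centralizer of $\Lambda_1$ in $\Gamma$. The squared displacement of $c\in\Lambda_2'$ is bounded on the $\Lambda_1$-translates of $F_1$, so it is constant on $Y_1$ by Lemma 2.1. Thus $c$ preserves $P(Y_1)=Y_1\times Y_1^\perp$ and acts on the first factor by a Clifford translation. This translation is trivial, since otherwise its direction would be fixed by $\Lambda$. So $\Lambda_2'$ acts only on the second factor. It acts cocompactly on the fixed set $Y_2'\supset Y_2$ of $\Lambda_1$ in $Y_1^\perp$.

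Repeat the argument with the centralizer $\Lambda_1'\supset\Lambda_1$ of $\Lambda_2'$. Its elements have bounded displacement on $Y_2'$, so they act trivially on this factor of $P(Y_2')$. They act cocompactly on the fixed set $Y_1'$ of $\Lambda_2'$ in the other factor. The subspace $Y_1'\times Y_2'$ is closed and $\Lambda$-invariant.

*Case 3: $\Lambda$ is an irreducible lattice in $G=G^\circ$, which has at least two simple factors.* Split $Y$ according to the simple factors. If each acts transitively on its factor of $Y$, then $Y$ is closed. Otherwise write
$$G=G_1\times G',\qquad Y=A\times B,\qquad F=F_A\times F_B,$$
where $G_1$ is simple and not transitive on $A$. By minimality $Y$ has no Euclidean factor.

The space $A$ is irreducible. Indeed, $G_1$ acts properly on each of its de Rham factors, whereas $F_A$ is a product over those factors and stays near a $G_1$-orbit. Also $A$ is not symmetric. Otherwise $G_1$ would have a totally geodesic orbit [Mos55], contradicting minimality.

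Let $\mathcal O$ be a component of the manifold of full frames adapted to $A\times B$, and let $Z$ be the Zariski closure of its image. Then $Z$ is irreducible and satisfies the assumptions preceding Proposition 4.1. Choose a generic $z\in\mathcal O$. We claim that $T_zZ=\mathcal D_1+\mathcal D_2$.

Let $\mathcal N$ be the space of normal parts of $T_zZ$. Parallel translation and rotation of frames preserve $Z$ and are transitive on $\mathcal O$. Hence $\mathcal N$ does not depend on the frame in $\mathcal O$, and $\Lambda$ acts on it. By Margulis superrigidity [Mar91], this action is virtually $\rho(\lambda)\kappa(\lambda)$. Here $\rho$ is a representation of a finite cover of $G$, and $\kappa$ is bounded and commutes with $\rho$. Cocompactness gives
$$|J|_1(gx)\asymp\|\rho(g)^{-1}J\|\qquad(g\in G),\tag{4.1}$$
uniformly for $x$ in a compact subset of $Y$.

Choose $\lambda\in\Lambda$ whose component $\lambda'\in G'$ is $\mathbb R$-regular, and let $\ell\subset B$ be an axis of $\lambda'$. Let $E\subset\mathcal N$ be the sum of the eigenspaces of $\rho(\lambda')$ with a given modulus different from one. It is $G_1$-invariant. By (4.1), Lemma 2.2 applies to $E$ on $\ell\times A$, and
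$$\beta_{gq}(J)\asymp\|\rho(g)^{-1}J\|^2\qquad(g\in G_1),$$
uniformly for $q$ in a compact set.

Since $G_1$ acts on $E$ with determinant one, $\psi$ is bounded on each $gF_A$. By Lemma 2.1 it is constant on their closed convex hull, which has interior in $A$. As $A$ is not symmetric, $\beta$ is constant there. So $\rho(G_1)$ is bounded on $E$, hence trivial on $E$.

These spaces $E$ generate all nontrivial irreducible $G'$-submodules of $\mathcal N$. Therefore $\mathcal N=\mathcal N^{G_1}+\mathcal N^{G'}$. If $J\in\mathcal N^{G'}$, then $|J|^2$ is bounded on each $\{a\}\times gF_B$. So it is constant on $\{a\}\times B$, and $J$ is parallel along $B$. Likewise the fields in $\mathcal N^{G_1}$ are parallel along $A$.

Let $J\in T_zZ$ have normal part parallel along $B$. The $TA$-component of $J|_B$ is an affine function on $B$, hence constant. The $TB$-component can be removed by moving the $B$-frame within $\mathcal O$, which is a direction in $\mathcal D_2$. What remains lies in $\mathcal D_1$. The same argument applies with $A$ and $B$ exchanged, and the claim follows.

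Proposition 4.1 now gives a product lattice $\Lambda^+<G^+$ with an orbit near all of $Y$. In particular, $\Lambda\cap\Lambda^+$ has finite index in $\Lambda$. By minimality, the hull of $G^+F$ contains $Y$. If it equals $Y$, then $\Lambda^+$ acts cocompactly on $Y$. Otherwise the induction hypothesis applies to $\Lambda^+$. $\square$

*Proof of Theorem 3.5 for reducible families.* If $\bigcap H_i\ne0$, take $V_1=\bigcap H_i$. Otherwise take any decomposition witnessing reducibility. By Lemma 3.4, $TZ=\mathcal D_1+\mathcal D_2$. Apply Propositions 4.1 and 4.2 at a regular point. The nearby flats are maximal and lie within bounded distance of the resulting closed subspace, so they lie in it. $\square$

## 5. IRREDUCIBLE WALLS

In this section the walls of $Z$ are irreducible. So the $\nu_i$ span $\mathbb R^k$, and each is nonorthogonal to another. By Lemma 3.4, $\mathcal E$ consists of the translations. A generic point is *periodic* if its flat is closed and maximal. Periodic points are regular.

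**Lemma 5.1.** *Every regular point is a limit of periodic points.*

*Proof.* Let $z$ be regular and recurrent in a direction $a\notin\bigcup H_i$. On a small neighborhood $U$ of $z$ in $\tilde Z^\circ$, choose a submersion $u:U\to\mathbb R^d$ whose fibers are the local translation orbits. For $z'\in U$ and $\xi\in\mathbb R^d$, let $J$ be the normal field with $du(J)=\xi$, and put $q_{z'}(\xi)=\langle J,\nabla_aJ\rangle(0)$.

Choose $T\ge2$ and $\gamma\in\Gamma$ so that $\Psi(z')=\gamma^{-1}(Ta\cdot z')$ moves $z$ very little. Suppose that $z'$ and $\Psi z'$ lie in $U$, and put $\eta=du(d\Psi\,J)$. No nonzero normal field at $z$ is parallel along $a$. So, if $U$ is small,
$$q_{\Psi z'}(\eta)-q_{z'}(\xi)\ge\int_0^T|\nabla_aJ(ta)|^2dt\ge2c(|\xi|^2+|\eta|^2),$$
with $c>0$ independent of $T$. Shrinking $U$ in advance, we get $q_z(\eta)-q_z(\xi)\ge c(|\xi|^2+|\eta|^2)$. Hence
$$|\xi|+|\eta|\le C|\eta-\xi|.\tag{5.1}$$

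Put $e=u(\Psi z)-u(z)$. By (5.1), there is a curve $z_s$ starting at $z$, tangent to the normal fields, along which $u(\Psi z_s)-u(z_s)=(1-s)e$. Both $z_s$ and $\Psi z_s$ have speed $O(|e|)$, so they stay in $U$ until $s=1$. Thus $\gamma z_1=y\cdot z_1$ for some $y$.

By (5.1) again, the orbit of $z_1$ is open in the compact analytic set $\{z'\in Z:y\cdot z'=z'\}$. So the orbit has finite $k$-dimensional measure, and the flat of $z_1$ is closed. It is maximal because $z_1$ is near $z$. $\square$

Generically, $\mathcal K_i=\mathcal E\oplus\mathcal J_i$ consists of all fields in $TZ$ parallel along $H_i$. Its integral curves are exactly the curves along which the maps $f_z|_{H_i}$ remain parallel, so it is integrable. The flats in the local leaf through $z$ have the form $H_i\times\gamma'$, where the $\gamma'$ are geodesics in the cross section of $P(f_z(H_i))$. Their hull is a product
$$P_i(z)=H_i\times Y_i(z).$$

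The subspaces $P_i(z)$ depend analytically on generic $z$. To see this, take all leafwise derivatives of $z'\mapsto\exp_{\pi z}^{-1}(\pi z')$ at $z'=z$. By Cartan's criterion for totally geodesic submanifolds, $T_{\pi z}P_i(z)$ is the smallest linear space containing these vectors and closed under the tensors $\nabla^jR$. It is therefore spanned by global analytic sections.

**Lemma 5.2.** *Generically, the fields in $\mathcal J_j$ are normal to $P_i$ for $j\ne i$. In particular, $\mathcal J_i$ and $\mathcal J_j$ are pointwise orthogonal.*

*Proof.* It suffices to check this at regular points. Choose $b\in H_i\setminus H_j$. A parallel field $v$ along $f_z(\mathbb Rb)$ tangent to $P_i$ satisfies $R(v,b)b=0$, so $\langle J,v\rangle$ is affine for every Jacobi field $J$. If $J\in E_\chi\subset\mathcal J_j$, this function tends to zero in one direction, and hence vanishes. $\square$

Fix a periodic point $z$. Let $F$ be its flat, and let $\Delta<\Gamma$ act on $F$ as a lattice of translations. Put
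$$m_\chi=\dim\{J\in E_\chi: e^{-\chi}|J|\text{ is bounded on }F\}.$$
A common eigenvector of $\Delta$ in the complexification of $E_\chi$ shows that $m_\chi\ge1$. A wall is *two-sided* at $z$ if exponents of both signs have it as their kernel, and *one-sided* otherwise. Orient each $\nu_i$ so that some exponent with kernel $H_i$ is positive on it, and put
$$\sigma_i=\sum_{\ker\chi\ne H_i}m_\chi\,\chi(\nu_i).$$

**Lemma 5.3.** *We have $\sigma_i\ge0$. If $H_i$ is two-sided, then $\sigma_i=0$ and $Y_i(z)$ is a rank one symmetric space of noncompact type.*

*Proof.* Write $P_i(z)=H\times Y$ and $F=H\times\gamma$. The geodesics $\gamma'$ of the local leaf have no other parallels in $Y$, because their flats are maximal. So $Y$ is irreducible. Also $\dim Y\ge2$.

Let $E$ be the space of normal Jacobi fields along $H\times Y$ obtained by varying $P_i$ within the family. Since $P_i$ is constant on leaves, $E$ is the same at all points $z'$ of the local leaf. By Lemma 5.2, restriction to the flat of $z'$ identifies $E$ with $\bigoplus_{j\ne i}\mathcal J_j(z')$. The group $\Delta$ acts on $H\times Y$ and on $E$.

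Choose a unit vector $b\in H$ lying in no other wall. Choose $\delta_t\in\Delta$ with translation vector at bounded distance from $tb$. For every $q\in Y$,
$$|J|_1(tb,q)\asymp\|\delta_t^{-1}J\|.$$
Let $E^\theta$ consist of the fields for which $e^{-\theta t}\|\delta_t^{-1}J\|$ is bounded on $\mathbb R$. It is nonzero only for finitely many $\theta$, all nonzero. It is $\Delta$-invariant, and the operators $e^{-\theta t}\delta_t^{-1}$ on it are bounded together with their inverses. So Lemma 2.2 applies to each $E^\theta$ on $\mathbb Rb\times Y$. Let $\psi$ be the sum of the resulting convex functions.

We compute $\psi$ along $\gamma'$. By orthogonality,
$$E^\theta=\bigoplus_{j\ne i}E^\theta\cap\mathcal J_j(z').$$
The dimensions of the summands are upper semicontinuous in $z'$ and have constant sum, so they are constant near $z$. For $J\in\mathcal J_j(z')$, the norm $|J(tb+s\nu_i)|$ depends only on $t+c_js$, where $c_j=\langle\nu_j,\nu_i\rangle/\langle\nu_j,b\rangle$. Hence, on the $j$th summand,
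$$\beta_{\gamma'(s)}=e^{2\theta c_js}\beta_{\gamma'(0)}.\tag{5.2}$$
At $z$ this summand has dimension $m_\chi$, where $\ker\chi=H_j$ and $\chi(b)=\theta$. Moreover $\theta c_j=\chi(\nu_i)$. Thus $\psi$ is affine along every nearby $\gamma'$, with slope $2\sigma_i$.

Some field in $\mathcal J_i$ grows in direction $\nu_i$. Moving in that direction within the leaf gives a geodesic $\gamma'$ for which the convex function $d(\gamma(s),\gamma'(s))$ increases somewhere. So $\gamma'(\infty)\ne\gamma(\infty)$. Since $\gamma$ is an axis of an isometry of $Y$ and bounds no flat half plane, these two points are joined by a geodesic of $Y$ [Bal95, III.3]. If $\sigma_i<0$, the convex function $\psi$ tends to $-\infty$ at both ends of that geodesic, which is impossible.

If $H_i$ is two-sided, the same argument with $-\nu_i$ gives $\sigma_i=0$. By Lemma 2.1, $\psi$ is then constant on the closed convex hull of the $\gamma'$, so each of its summands is affine there. Some $c_j$ is nonzero, so by (5.2) some $\beta$ is nonconstant. Lemma 2.2 shows that $Y$ is symmetric. Its rank is one because $\gamma$ has no other parallel. $\square$

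**Lemma 5.4.** *After shrinking $Z^\circ$, the following holds. If $H_i$ is two-sided at a periodic point $z$, then $\mathcal J_i(z)$ consists of all Jacobi fields of $Y_i(z)$ normal to $\gamma$, extended in parallel along $H_i$.*

*Proof.* If these periodic points are not Zariski dense, remove their closure. Assume that they are dense. At one of them, the geodesics of the local leaf form an analytic submanifold $\mathcal Y$ of the space of oriented geodesics of $Y=Y_i(z)$.

The stabilizer of $\gamma$ in $\operatorname{Isom}(Y)$ is the product of the transvections along $\gamma$ and a compact group. The stabilizer in it of any finite jet of $\mathcal Y$ at $\gamma$ is real algebraic and contains the image of $\Delta$. By the real Jordan decomposition it contains the transvections. So they preserve the germ of $\mathcal Y$.

We transfer this property to the whole leaf. For any frame $w$, let $\tau_{w,s}$ be the diffeomorphism of $X$ obtained by composing $\exp_{\pi w}^{-1}$, parallel translation to $f_w(s\nu_i)$, and $\exp$. Let it act on frames by its differential followed by orthonormalization. When $Y_i(w)$ is symmetric, it restricts to a transvection of $P_i(w)$.

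Let $\varphi$ be an analytic function vanishing on $Z$. We have shown that, at our periodic points $w$,
$$\varphi(\tau_{w,s}w')=0\quad\text{for small }s\text{ and all }w'\text{ near }w\text{ in its leaf}.$$
This amounts to the vanishing of all derivatives in $s$ and leafwise derivatives in $w'$, at $s=0$ and $w'=w$. These derivatives are global analytic functions of $w$. By density, the property holds at every generic $w$.

Apply it at the points of the leaf through $z$. The transvection field of every $\gamma'\in\mathcal Y$ is tangent to $\mathcal Y$ near $\gamma'$, hence along all of $\mathcal Y$. Let $L$ be the connected group generated by the Killing fields tangent to $\mathcal Y$.

A fixed point of $L$ at infinity would be an endpoint of every $\gamma'$. This is impossible, since both endpoints vary when the wall is two-sided. As $Y$ has rank one, the radical of $L$ therefore has a fixed point in $Y$. A Levi factor has a totally geodesic orbit in the fixed set of the radical [Mos55]. This orbit is $L$-invariant, so it contains every axis $\gamma'$ and equals $Y$. Hence $L=\operatorname{Isom}(Y)^\circ$, and $\mathcal Y$ is open in the space of geodesics. $\square$

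**Lemma 5.5.** *Every wall is two-sided at every periodic point.*

*Proof.* Let $y\in\mathbb R^k$ be dual to $\sum m_\chi\chi$. For a two-sided wall, Lemma 5.4 shows that the exponents with kernel $H_i$ occur in pairs $\pm\chi$ with $m_\chi=m_{-\chi}$. So $\langle y,\nu_i\rangle=\sigma_i=0$. For a one-sided wall, $\langle y,\nu_i\rangle>\sigma_i\ge0$.

Let $\phi_t$ be translation by $ty$. It preserves the norms of fields in $\mathcal E$ and in the two-sided $\mathcal J_i$. A nonzero field $J$ in a one-sided $\mathcal J_i(z)$ decays in backward time. So the convex function $\|d\phi_tJ\|^2$ has positive derivative at $t=0$, and this persists on a neighborhood $U$ of $z$ in $Z^\circ$.

By Lemma 5.2 and convexity, $\phi_1$ decreases no norm on $O=\bigcup_{t\ge0}\phi_t(U)$. If there is a one-sided wall, its Jacobian exceeds one on $U$. But $O$ has finite volume and $\phi_1(O)\subset O$, a contradiction. $\square$

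*Proof of Theorem 3.5 for irreducible walls.* By Lemma 5.1, the component contains a periodic point $z$. By Lemmas 5.2, 5.4 and 5.5, the rank of $\pi$ at $z$ is
$$m=k+\sum_i(\dim Y_i-1).$$
We may assume that this rank is constant on $Z^\circ$. So $\pi$ maps a small neighborhood $U$ of $z$ onto an $m$-dimensional submanifold $N$.

Fix $a\notin\bigcup H_i$. By Lemma 5.4, the map $U\times\mathbb R^k\to TN$ given by $(z',y)\mapsto z'(y)$ is a submersion at $(z,a)$. Its values are initial vectors of geodesics lying locally in $N$. Hence the second fundamental form of $N$ vanishes near $\pi z$. Thus $N$ extends to an $m$-dimensional $\Delta$-invariant subspace $W$ containing the flats of $U$.

Let $\Omega\subset TW$ be the set of vectors tangent to the $\Delta$-translates of these flats. The same submersion argument shows that $\Omega$ is a neighborhood of the parallel field $a$ along $F$.

Let $c$ be a ray in $W$, with arbitrary initial point, asymptotic to $f_z(ta)$. We claim that $d(c(t),F)\to0$. Otherwise, translating by $\Delta$ gives a geodesic in $W$ parallel to $f_z(\mathbb Ra)$ and outside $F$. But the normal space of $F$ in $W$ is the orthogonal sum of the spaces $TY_i\ominus\nu_i$. On each of them
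$$R(\cdot,a)a=\langle a,\nu_i\rangle^2R(\cdot,\nu_i)\nu_i$$
is negative definite. This proves the claim.

It follows that $c'(t)\in\Omega$ for large $t$, so $c(0)$ lies on a translate of a flat of $U$. Hence the image of $W$ in $M$ lies in the closure of $\pi(Z^\circ)$, which has finite $m$-dimensional measure. Thus $W$ is closed.

An open set of vectors of $W$ is tangent to flats in $W$. If $W$ had a geodesic with no other parallel, such geodesics would be dense [Bal95, III.3]. So $W$ has higher rank. $\square$

## 6. PROOF OF THE MAIN THEOREMS

*Proof of Theorem 1.1.* Say that a subspace *carries* a flat measure if its translates contain almost all the flats of that measure. By ergodicity, a set of positive measure suffices.

A closed subspace carrying a flat measure has no other parallel, so it is determined by its finitely generated stabilizer. Hence the closed higher rank subspaces carrying a flat measure form a countable list.

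Suppose that no finite part of the list carries all flat measures. Choose $\mu_j$ carried by none of the first $j$ members, and pass to a subsequence on one $\mathcal F_k$. Apply Proposition 3.3. One of the finitely many components of $Z^\circ$ has positive measure for infinitely many $\mu_j$. By Theorem 3.5, one closed higher rank subspace carries all of these, a contradiction. This proves (1) and, by ergodic decomposition, (2). Each $W_i$ obtained in this way contains a maximal flat.

For (3), let $h$ be the entropy of $S$, and let $S_k$ consist of the unit vectors tangent to $k$-flats. Take $k$ largest such that $S_k$ has entropy $h$. The $e_1$-flow on $\mathcal F_k$ is an isometric extension of the geodesic flow on $S_k$, so it has entropy $h$.

This flow extends to a smooth flow on $\mathcal V_k$, so measure entropy is upper semicontinuous [New89]. The measures of entropy $h$ on $\mathcal F_k$ therefore form a nonempty compact convex set. The group $\mathbb R^k$ preserves this set and has a fixed point in it. Some ergodic component $\mu$ of the fixed point has entropy $h$.

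If the flats of $\mu$ were not maximal, $S_{k+1}$ would have entropy $h$. So $\mu$ is a flat measure, and the $W_i$ carrying it has entropy at least $h$. The reverse inequality holds because every unit vector tangent to $W_i$ projects into $S$. $\square$

The next lemma is a variant of Avez's argument [Ave70]. A *limit* of a subspace means a limit of its $\Gamma$-translates.

**Lemma 6.1.** *If $S$ has zero entropy, then every higher rank subspace $P$ has a flat limit.*

*Proof.* Spanning sets for the flow on $S$ show that balls of radius $T$, in $P$ and in its limits, have volume $e^{o(T)}$ uniformly in their centers. Choose balls of $P$ with $\operatorname{vol}B(T_j+1)/\operatorname{vol}B(T_j)\to1$. Their normalized Liouville measures accumulate on a measure $\mu$ on the compact space of pairs consisting of a tangent plane to a limit of $P$ and a unit vector in it. This measure is invariant under the geodesic flow and uniform on the unit spheres.

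Let $\mathfrak j_T(v)\ge1$ be the area density of the sphere of radius $T$ in the limit subspace. Let $U(v)\ge0$ be the shape operator of the horosphere there. Shape operators of spheres dominate those of horospheres. By invariance and Jensen's inequality,
$$(T-1)\int\operatorname{tr}U\,d\mu\le\int\log\mathfrak j_T\,d\mu=o(T).$$
Thus $U=0$ almost everywhere. The Riccati equation shows that the subspaces in the support of $\mu$ are flat. $\square$

*Proof of Theorem 1.3.* Assume (1). Then every subgroup of $\Gamma$ is virtually abelian or acylindrically hyperbolic [HK05, Osi16]. This excludes $\mathbb Z\times\mathbb F_2$. It excludes irreducible higher rank lattices by Margulis' normal subgroup theorem. So (2) holds.

Let $W$ be a closed nonflat higher rank subspace. By rank rigidity and Eberlein's splitting theorems [Ebe96], its stabilizer is virtually an irreducible higher rank lattice, or virtually a product of two infinite groups of which one contains $\mathbb F_2$. So (2) implies (3).

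Theorem 1.1(3) shows that (3) implies (4). Lemma 6.1 gives the converse, since the limits of a closed subspace are its translates.

Finally assume (3) and (4). The $W_i$ are now closed maximal flats. We show that every parallel set of a geodesic, if it has dimension at least two, lies in a translate of some $W_i$. All flats then lie in members of a locally finite invariant family of flats, which is (1).

Let $P$ be a counterexample of largest dimension $m$. By Lemma 6.1 it has flat limits. If one of them is not maximal, it lies in a parallel set of dimension greater than $m$, and hence in a translate of some $W_i$. If all are maximal, their frames form a compact invariant set supporting a flat measure, and Theorem 1.1 applies. In either case, a limit of $P$ lies in some $T=W_i$.

For every geodesic $\ell\subset T$ we have $P(\ell)=T$. Otherwise $P(\ell)$ would have dimension greater than $m$ and would lie in a flat, contradicting the maximality of $T$.

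Choose translates $P_j$ of $P$ converging to a subspace of $T$, with convergent base points $x_j$. Since $P_j\not\subset T$, there is a 2-flat $F_j\subset P_j$ through $x_j$ which is not contained in $T$. The function $d(\cdot,T)$ is unbounded on $F_j$, by the preceding paragraph. It is less than one on discs about $x_j$ whose radii tend to infinity.

Recenter at a nearest point to $x_j$ where the function equals one, and translate by the stabilizer of $T$. In the limit we get a flat half plane on which $d(\cdot,T)\le1$, with equality at a boundary point. By convexity, its boundary line has constant distance one from $T$. This line is parallel to a geodesic $\ell\subset T$, contradicting $P(\ell)=T$. $\square$
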